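\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mydef}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\ez}{\mathbf e_z}
\newcommand{\bp}{\boldsymbol\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Contactless rebound in incompressible fluid-plate interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a curved elastic plate, clamped in a heavy ring, which is dropped onto a rigid bottom through an incompressible Navier--Stokes fluid. The problem is three-dimensional and axisymmetric, with no-slip conditions on all surfaces. First, we construct global weak solutions and show that the plate never touches the bottom. Then we let the viscosity and the damping of the plate vanish, in a regime of small Reynolds number and light plate. For every drop height, every weak solution converges to the perfectly elastic bounce of the dry unilateral contact problem: contact forms on a disc, detaches completely, and the body returns to its initial height. Finally, we show that a rigid plate of the same shape stays on the bottom in this limit. The proof combines an entropy identity which is uniform in the viscosity with a classification of the shapes that the plate can take in the limit. To our knowledge, this is the first proof of rebound in a vanishing viscosity limit for an elastic continuum in a no-slip fluid.
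\end{abstract}
\maketitle

\section{The model}

We write points as $(x,z)\in\mathbb R^2\times\mathbb R$, and put $r=|x|$, $B_s=\{r<s\}$ and $\Gamma=B_1$. The container is $\Omega=B_2\times(0,K)$. A rigid ring of radius one and mass one moves vertically in it, pulled down by a constant force $g>0$. An elastic plate is clamped in the ring. Its rest shape is a paraboloid of curvature $\kappa>0$, and it deforms in the vertical direction. At time $t$ it is the graph $\Gamma^\eta(t)$ of
\begin{equation}\label{shape}
\eta(t,x)=Z(t)+\frac\kappa2|x|^2+w(t,x),\quad x\in\Gamma,\qquad w=\partial_rw=0\ \text{ on }\partial\Gamma .
\end{equation}
Thus $Z+\kappa/2$ is the height of the ring, and $Z$ is the height that the tip would have without deformation.

The fluid has density $\varrho$ and viscosity $\mu$, and lies on both sides of the plate. It satisfies
\begin{equation}\label{NS}
\varrho(\partial_t\bu+\bu\cdot\nabla\bu)=\dv\mathbb T,\qquad \dv\bu=0\qquad\text{in }\Omega\setminus\Gamma^\eta(t),
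\end{equation}
where $\mathbb T=\mu(\nabla\bu+\nabla\bu^T)-p\mathbb I$, together with the no-slip conditions
\begin{equation}\label{noslip}
\bu=0\ \text{ on }\partial\Omega,\qquad \bu\circ\eta=\eta_t\ez\ \text{ on }\Gamma .
\end{equation}
Here $(\bu\circ\eta)(t,x):=\bu(t,x,\eta(t,x))$. The plate has surface density $m$ and Kelvin--Voigt damping $\tau$. The equations of the plate and the ring are
\begin{equation}\label{plate}
m\eta_{tt}+\Delta^2\eta+\tau\Delta^2\eta_t=\ez\cdot(\mathbb T^+-\mathbb T^-)(-\nabla\eta,1),
\qquad \ddot Z+g=\int_{\partial\Gamma}\partial_r\Delta(\eta+\tau\eta_t),
\end{equation}
where $\mathbb T^\pm$ are the stresses above and below the plate. The body is released from rest at a height $Z_0>0$:
\begin{equation}\label{data}
\eta(0)=\eta_0:=Z_0+\frac\kappa2|x|^2,\qquad \eta_t(0)=0,\qquad \bu(0)=0 .
\end{equation}
We consider axisymmetric motions without swirl. All functions of $x$ are therefore radial, and a prime denotes their $r$-derivative.

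The positive numbers $g,\kappa,Z_0$ are arbitrary and fixed. The height $K$ is fixed so large that the plate stays away from the lid (see Lemma~\ref{lem:A}). The parameters $\varrho,\mu,m,\tau$ belong to $(0,1]$, and we are interested in the limit $\eps\to0$, where
\begin{equation}\label{eps}
\eps^2:=\mu+\tau+\frac\varrho\mu+\frac{\varrho+m}{\tau}.
\end{equation}
For example, one may take $\mu=\tau\to0$ and $\varrho=m=\mu^2$. No relation between $\mu$ and $\tau$ is required.

\section{Weak formulation and main results}

We denote the $L^2$ norm and scalar product, on $\Gamma$ or on $\Omega$, by $\|\cdot\|$ and $(\cdot,\cdot)$. Let $V$ be the space of axisymmetric, swirl-free, solenoidal fields in $H_0^1(\Omega)$, extended by zero. Let $\cT=\mathbb R\oplus H^2_{0,\mathrm{rad}}(\Gamma)$, and write $\psi(1)$ for the boundary value of $\psi\in\cT$. The elastic energy and the dissipation are
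\[
\cE(\eta):=\frac12\|\Delta w\|^2=\frac12\|\Delta\eta\|^2-2\pi\kappa^2,\qquad
\cD:=\mu\|\nabla\bu\|^2+\tau\|\Delta\eta_t\|^2 .
\]
A pair $(\bp,\psi)$ with values in $V\times\cT$ is called \emph{flat} for $\eta$ if, for some $\delta>0$, we have $\bp=\psi\ez$ whenever $x\in\Gamma$ and $|z-\eta|<\delta$.

\begin{mydef}[\textbf{Weak solution}]\label{def}
A pair $(\bu,\eta)$, with $\eta$ of the form \eqref{shape}, is a weak solution of \eqref{NS}--\eqref{data} on $[0,T)$ if the following conditions hold.
\begin{enumerate}
\item On compact subintervals of $[0,T)$ we have $\bu\in L^\infty_tL^2\cap L^2_tV$, $Z\in W^{1,\infty}_t$ and $w\in W^{1,\infty}_tL^2\cap H^1_tH_0^2$. Moreover, $\eta(0)=\eta_0$ and $0<\eta<K$ on $[0,T)\times\overline\Gamma$.
\item The coupling $\bu\circ\eta=\eta_t\ez$ holds a.e.
\item Every flat pair $(\bp,\psi)\in H^1(0,T;V\times\cT)$ with compact support in $[0,T)$ satisfies
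\begin{multline}\label{weak}
\int_0^T\Big[\dot Z\psi_t(1)+m(\eta_t,\psi_t)+\varrho(\bu,\bp_t)+\varrho(\bu\otimes\bu,\nabla\bp)\\
-\mu(\nabla\bu,\nabla\bp)-(\Delta\eta+\tau\Delta\eta_t,\Delta\psi)-g\psi(1)\Big]\,dt=0 .
\end{multline}
\item For a.a. $t\in(0,T)$,
\begin{equation}\label{energy}
\frac12\dot Z^2+gZ+\cE(\eta)+\frac m2\|\eta_t\|^2+\frac\varrho2\|\bu\|^2+\int_0^t\cD\le gZ_0 .
\end{equation}
\end{enumerate}
\end{mydef}

The first result says that there is no collision as long as the parameters are positive.

\begin{thm}[\textbf{Global existence without contact}]\label{main1}
For all $\varrho,\mu,m,\tau\in(0,1]$ there is a weak solution on $[0,\infty)$. Every weak solution on a bounded interval $[0,T)$ satisfies $\inf_{[0,T)\times\Gamma}\eta>0$.
\end{thm}

To state the main result, we describe the motion without fluid, above a bottom which can push but cannot pull. For $Z>-\kappa/2$, let $\eta_*(Z)$ minimize $\cE$ among all $\eta\ge0$ of the form \eqref{shape} with this value of $Z$. Put
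\[
\Phi(Z):=\cE(\eta_*(Z)),\qquad F_*(Z):=-\Phi'(Z).
\]
These functions are computed in Lemma~\ref{lem:dry}. For $Z\ge0$ the plate is undeformed and $F_*=0$. For $Z<0$ it lies flat on the bottom over a disc of positive radius, and $F_*>0$. The \emph{dry bounce} is the solution of
\begin{equation}\label{dry}
\ddot Z_*=F_*(Z_*)-g,\qquad Z_*(0)=Z_0,\quad \dot Z_*(0)=0 .
\end{equation}
It conserves energy and is periodic. In each period the tip arrives at the bottom with speed $\sqrt{2gZ_0}$, a contact disc grows and then shrinks to a point, and the body leaves with the same speed.

\begin{thm}[\textbf{Elastic rebound}]\label{main2}
Let $(\bu_n,\eta_n)$ be any weak solutions on $[0,\infty)$ whose parameters satisfy $\eps_n\to0$. Then, for every $T>0$,
\[
\esssup_{0<t<T}\Big(|\dot Z_n(t)-\dot Z_*(t)|+\big\|\eta_n(t)-\eta_*(Z_*(t))\big\|_{H^2(\Gamma)}\Big)+\int_0^T\cD_n\longrightarrow0 .
\]
In particular, the coefficient of restitution of each impact tends to one, for every $Z_0>0$.
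\end{thm}

The last result shows that the deformation is essential. By a \emph{rigid weak solution} we mean a weak solution with $w\equiv0$ and with $\cT$ replaced by the constants.

\begin{thm}[\textbf{No rebound without deformation}]\label{main3}
Rigid weak solutions exist on $[0,\infty)$. If $\eps_n\to0$, then any sequence of them satisfies
\[
Z_n(t)\longrightarrow\max\{Z_0-gt^2/2,\,0\}\qquad\text{locally uniformly in }t\ge0 .
\]
\end{thm}

\section{Literature review and discussion}

Hillairet \cite{H} and Hillairet and Takahashi \cite{HT} showed that a rigid disc or ball does not reach a flat wall through a viscous incompressible fluid with no-slip conditions. Grandmont and Hillairet \cite{GH} proved the absence of contact for a damped beam in two dimensions, and Liu \cite{Liu} recently removed the damping. Conditional results are known for compressible fluids \cite{BR} and in three dimensions \cite{BKLM}. With Navier slip, contact can occur \cite{TW}. These works concern the approach to the wall at a fixed viscosity.

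Much less is known about what follows the approach. The weak solutions of Casanova, Grandmont and Hillairet \cite{CGH} exist regardless of contact, but their formulation does not decide whether the beam leaves the wall. Trifunovi\'c \cite{T}, whose paper is our starting point, proved detachment of a plate above a compressible fluid. His argument uses the positivity of the pressure, and he singles out the incompressible case as an open direction. In that case the fluid pulls on a receding body as strongly as it pushes on an approaching one.

The no-collision results make it natural to ask about detachment in the limit of small viscosity: does the body leave the wall with a velocity that does not vanish with $\mu$? The physical theory of this process goes back to Davis, Serayssol and Hinch \cite{DSH}, who coupled lubrication to quasi-static elasticity. For a rigid particle the limit is adhesive, as in the gluey particle model of Maury \cite{M}; Theorem~\ref{main3} is the counterpart of this fact for our system. The work closest to Theorem~\ref{main2} is that of Gravina, Schwarzacher, Sou\v cek and T\r uma \cite{GSST}. They proved rebound for a reduced model of ordinary differential equations, compared it with finite element solutions of the full system, and conjectured that a physically meaningful rebound requires a qualitative change of shape. For recent computations see \cite{R}. Theorems~\ref{main2} and~\ref{main3} establish this picture for a coupled Navier--Stokes--plate system and identify the limit. The change of shape is the formation of the flat disc, and it is derived from the equations.

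Let us explain the proof. Energy alone does not determine the limit, because the plate could stick to the bottom or enclose pockets of fluid. We use the entropy $6\mu\int\zeta/\eta$, where $\zeta$ is a cut-off. It is of the type introduced for thin films in \cite{BF}, and we obtain it from the three-dimensional version of the test field of \cite{GH}. Flat test functions are used as in \cite{CGH}. The new points are the following.
\begin{enumerate}
\item The errors in the entropy identity vanish as $\eps\to0$. This gives a uniform interior $L^2_tH^3$ bound, and a sign for the time integral of the limiting entropy production.
\item Every limiting shape with $H^3$ regularity pushes the ring at most as much as $\eta_*$ does. While $Z<0$, a Pohozaev identity bounds the deficit \emph{linearly} by the excess of elastic energy. Hence no energy is lost during the compression and the recovery.
\item The dry shapes produce no entropy, and a shape which holds the body down has negative entropy production. At the end of the recovery there is thus no entropy left to spend on adhesion.
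\end{enumerate}

The scope of the results is limited in three ways.
\begin{enumerate}
\item \textbf{The regime.} Condition \eqref{eps} describes a large Stokes number, a small Reynolds number and an overdamped plate. We do not treat $\mu\to0$ at a fixed fluid density.
\item \textbf{Symmetry.} The classification of limiting shapes uses radial symmetry in an essential way.
\item \textbf{Contact.} By Theorem~\ref{main1}, contact forms and detaches only in the limit. We do not consider initial data with contact.
\end{enumerate}

\section{Construction of global weak solutions -- proof of Theorem \ref{main1}}

Constants $C$ depend only on $g,\kappa,Z_0,K$ unless indicated otherwise. Let $\cA$ be the set of all $\eta\ge0$ of the form \eqref{shape} with $Z\le Z_0$ and $\cE(\eta)\le g(Z_0+\kappa/2)$. Since $Z\ge-\kappa/2$, inequality \eqref{energy} shows that a weak solution has $\eta(t)\in\cA$ for all $t$, and that
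\begin{equation}\label{bounds}
|\dot Z|+\sqrt m\,\|\eta_t\|+\sqrt\varrho\,\|\bu\|+\int_0^t\cD\le C,\qquad
\|\eta_t\|_{H^2}\le C(1+\|\Delta\eta_t\|).
\end{equation}
By Lemma~\ref{lem:A}, there are $r_0\in(0,1)$ and $c_0>0$ such that every $\eta\in\cA$ satisfies
\begin{equation}\label{Abounds}
\|\eta\|_{H^2}+\|\nabla\eta\|_{L^\infty}\le C,\qquad \eta\le K-2,\qquad \eta\ge c_0\ \text{ for }r_0\le r\le1 .
\end{equation}

\subsection{Test functions}

For a radial vector field $q(x)$ and an axisymmetric scalar $f(x,z)$, the field
\[
\bp[q,f]:=\big(-q\,\partial_zf,\ \dv_x(qf)\big)
\]
is solenoidal. Given $\psi\in\cT$, extend it by $\psi(1)$ outside $\Gamma$ and put
\[
q_\psi(x):=\xi(r)\frac{x}{r^2}\int_0^r\psi(s)\,s\,ds ,
\]
where $\xi$ is smooth, equals one on $[0,1]$ and vanishes near $2$. Then $\dv q_\psi=\psi$ on $\Gamma$ and $\|q_\psi\|_{H^2}\le C\|\psi\|_{H^1}$. For $c>0$ choose $f_c\in C_c^\infty(0,K)$ equal to one on $[c/2,K-1]$, and define
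\[
E_c\psi:=\bp[q_\psi,f_c(z)],\qquad\text{so that}\qquad \|\nabla E_c\psi\|\le C(c)\|\psi\|_{H^1}.
\]
The pair $(E_c\psi,\psi)$ is flat for every $\eta$ with $c\le\eta\le K-2$ on $\overline\Gamma\cap\operatorname{supp}q_\psi$.

\subsection{The approximate problem}

For $k\in\mathbb N$ we drop the restrictions on the range of $\eta$ and penalize the coupling. That is, we require \eqref{weak} for all pairs, flat or not, with the additional integrand
\[
-k\,(\bu\circ\eta-\eta_t\ez,\ \bp\circ\eta-\psi\ez).
\]
This problem is posed on a fixed domain and is solved by the Leray--Hopf scheme in $V\times\cT$. Indeed, the Galerkin equations have a continuous right-hand side by \eqref{tr}. Testing with $(\bu,\eta_t)$ gives \eqref{energy}, with $k\|\bu\circ\eta-\eta_t\ez\|^2$ added to $\cD$. Since $Z_0-Z\le\int_0^t|\dot Z|$, this gives bounds on every finite time interval. The Aubin--Lions lemma yields strong convergence of $\bu$ in $L^2_tL^2$, and $\eta$ converges uniformly. By \eqref{tr}, the traces then converge strongly in $L^2_tL^2$. We obtain solutions $(\bu_k,\eta_k)$ on $[0,\infty)$ which satisfy the penalized energy inequality.

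\subsection{Passing to the limit $k\to\infty$}

Along a subsequence, $(\bu_k,\eta_k)$ converges weakly to some $(\bu,\eta)$ in the spaces of Definition~\ref{def}, and $\eta_k\to\eta$ locally uniformly in $[0,\infty)\times\overline\Gamma$. The energy inequality follows by lower semicontinuity. The penalty and \eqref{tr} give
\begin{equation}\label{pen}
\bu_k\circ\eta-\partial_t\eta_k\,\ez\to0\quad\text{in }L^2_tL^2,
\end{equation}
so the limit satisfies the coupling condition.

Let $[0,T_*)$ be the maximal interval on which $\min\eta>0$, and let $T<T_*$. A pair which is flat for $\eta$ on $[0,T]$ is flat for $\eta_k$ when $k$ is large, and its penalty term then vanishes. To obtain \eqref{weak}, it remains to show that $\bu_k\to\bu$ in $L^2((0,T)\times\Omega)$.

Let $H$ be the completion of $V\times\cT$ for the norm
\[
\|(\bv,\psi)\|_H^2=\varrho\|\bv\|^2+m\|\psi\|^2+\psi(1)^2 .
\]
The embedding $V\times\cT\subset H$ is compact. Fix $\bar t\in[0,T]$ and put $\bar\eta=\eta(\bar t)$. By Lemma~\ref{lem:dense}, there is a sequence $\Psi_j$ of flat pairs for $\bar\eta$ whose span is $H$-dense in $\{(\bv,\psi):\bv\circ\bar\eta=\psi\ez\}$. For every $\theta>0$ there is $J$ such that all $U=(\bv,\psi)\in V\times\cT$ satisfy
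\begin{equation}\label{ehr}
\|U\|_H\le\theta\|U\|_{V\times\cT}+J\|\bv\circ\bar\eta-\psi\ez\|+J\sum_{j\le J}|(U,\Psi_j)_H| .
\end{equation}
Otherwise, compactness would give a unit vector of $H$ which satisfies the constraint and is orthogonal to all $\Psi_j$.

Choose an interval $I$ around $\bar t$ on which $\Psi_1,\dots,\Psi_J$ are flat for $\eta$ and $J\|\eta(t)-\bar\eta\|_{L^\infty}^{1/2}\le\theta$. For large $k$, the functions $((\bu_k,\partial_t\eta_k),\Psi_j)_H$ are bounded in $W^{1,4/3}(I)$ by the equation, so they converge uniformly. Apply \eqref{ehr} to $U_k=(\bu_k-\bu,\partial_t\eta_k-\eta_t)$ and use \eqref{tr} and \eqref{pen}. This gives
\[
\|U_k\|_{L^2(I;H)}\le C\theta\|U_k\|_{L^2(I;V\times\cT)}+o(1).
\]
Cover $[0,T]$ by finitely many such intervals, with each point in at most two of them. Since $\theta$ is arbitrary, $U_k\to0$ in $L^2(0,T;H)$. Hence $(\bu,\eta)$ is a weak solution on $[0,T_*)$.

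\subsection{Deriving the entropy identity}

Fix $\zeta=\zeta_1^6$, where $\zeta_1\in C_c^\infty(\Gamma)$ is radial, $0\le\zeta_1\le1$, and $\zeta_1=1$ near $\overline B_{r_0}$. For $\eta\in\cA$ define
\[
q^\eta:=\zeta\nabla\eta,\qquad \psi^\eta:=\dv q^\eta,\qquad
N(\eta)^2:=\int_\Gamma\zeta|\nabla\Delta\eta|^2,\qquad
P(\eta):=-\int_\Gamma\nabla\Delta\eta\cdot\nabla\psi^\eta ,
\]
the last one when $N(\eta)<\infty$. We call $P$ the entropy production. We have
\[
\nabla\psi^\eta=\zeta\nabla\Delta\eta+G(\eta),\qquad
G(\eta):=\Delta\eta\,\nabla\zeta+\nabla(\nabla\zeta\cdot\nabla\eta),
\]
and $|G|\le C\zeta^{2/3}(|\nabla^2\eta|+|\nabla\eta|)$. Since $q^\eta$ is a compactly supported gradient, $\|\nabla^2q^\eta\|=\|\nabla\psi^\eta\|$. Consequently,
\begin{equation}\label{PN}
|P+N^2|\le CN,\qquad P\le C-\frac12N^2,\qquad \|q^\eta\|_{H^2}+\|\dv G\|\le C(1+N).
\end{equation}
Moreover,
\begin{equation}\label{usc}
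\limsup P(\eta_n)\le P(\eta)\quad\text{if $\eta_n\rightharpoonup\eta$ in $H^2$ and $N(\eta_n)$ is bounded.}
\end{equation}
Indeed, $\zeta^{1/2}\nabla\Delta\eta_n$ converges weakly in $L^2$. By Rellich's theorem in $\{\zeta>0\}$ and the remaining factor $\zeta^{1/6}$, the sequence $\zeta^{-1/2}G(\eta_n)$ converges strongly in $L^2$.

Let $\chi(y)=3y^2-2y^3$. Let $f^+$ be smooth, equal to one for $z\le K-1$ and to zero near $K$. For $\eta>0$ put
\[
f^\eta:=\begin{cases}\chi(z/\eta),&z\le\eta,\\ f^+(z),&z\ge\eta,\end{cases}
\qquad \bp^\eta:=\bp[q^\eta,f^\eta].
\]
If $\eta\in H^3_{\mathrm{loc}}$, then $\bp^\eta\in V$ and $\bp^\eta\circ\eta=\psi^\eta\ez$. It is essential that the constants in the next lemma do not depend on $\min\eta$.

\begin{lem}\label{lem:fluid}
Let $(\bu,\eta)$ be a weak solution, or a rigid weak solution, with $\eta(t)\in H^3_{\mathrm{loc}}(\Gamma)$ for a.a. $t$. Then $\|\bp^\eta\|\le C$, and for a.a. $t$,
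\[
\Big|\mu(\nabla\bu,\nabla\bp^\eta)+6\mu\frac d{dt}\int_\Gamma\frac\zeta\eta\Big|
+\varrho|(\bu,\partial_t\bp^\eta)|+\varrho|(\bu\otimes\bu,\nabla\bp^\eta)|
\le C\big(\eps\sqrt{\cD}\,(1+N)+\eps^2\cD\big).
\]
\end{lem}

\begin{proof}
Write $q=q^\eta$, $\bp^\eta=(\bp_h,\varphi_3)$, $\bu=(\bu_h,u_3)$, and let $\Omega^\eta=\{x\in\Gamma,\ 0<z<\eta\}$ be the gap. Put
\[
\Lambda:=\frac{|\nabla\eta|}{\sqrt\eta},\qquad A_1:=|\nabla q|+|\nabla^2\eta|+\Lambda^2,\qquad
A_2:=|\nabla^2q|+\frac{|\nabla\eta|}\eta A_1 .
\]
Outside $B_{r_0}$ the function $\Lambda$ is bounded, and inside we have $\nabla^2\eta=\nabla q$. By the Gagliardo--Nirenberg inequality,
\[
\|\nabla q\|_{L^3}^3\le C\|\nabla q\|^2\|\nabla^2q\|\le C(1+N).
\]
Lemma~\ref{lem:Lambda} and H\"older's inequality therefore give
\begin{equation}\label{A12}
\|A_1\|\le C,\qquad \|A_2\|_{L^2(\Omega^\eta)}=\|\sqrt\eta A_2\|\le C\|\nabla^2q\|+\|\Lambda A_1\|\le C(1+N).
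\end{equation}
Differentiating $q\chi(z/\eta)$ and using \eqref{Abounds}, we find in $\Omega^\eta$
\begin{equation}\label{point}
\begin{gathered}
|\bp_h|\le\frac{C\Lambda}{\sqrt\eta},\qquad |\varphi_3|\le CA_1,\qquad |\partial_z\bp_h|\le\frac C{\eta^2},\qquad
|\nabla_x\bp_h|+|\partial_z\varphi_3|\le\frac{CA_1}\eta,\\
|\nabla_x\varphi_3|+\eta|\nabla_x^2\bp_h|\le CA_2,\qquad
\eta|\partial_t\bp^\eta|\le C\Big(|\nabla^2\eta_t|+|\nabla\eta_t|+\Big(A_1+\frac\Lambda{\sqrt\eta}\Big)|\eta_t|\Big).
\end{gathered}
\end{equation}
Above the plate, $\bp^\eta=\bp[q,f^+]$. There, $|\nabla\bp^\eta|\le C(|q|+|\nabla q|+|\nabla^2q|)$ and $|\partial_t\bp^\eta|\le C(|q_t|+|\nabla q_t|)$. The bound on $\|\bp^\eta\|$ follows.

\emph{The viscous term.} By \eqref{PN} and \eqref{A12}, the integral above the plate and the term $\int_{\Omega^\eta}\nabla_xu_3\cdot\nabla_x\varphi_3$ are bounded by $C\|\nabla\bu\|(1+N)$. The field $\bu_h$ vanishes on the plate and on the bottom, and $\bp^\eta$ vanishes near $r=1$. Using that both fields are solenoidal and integrating by parts, we get
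\[
\int_{\Omega^\eta}\big(\nabla_x\bu_h:\nabla_x\bp_h+\partial_zu_3\,\partial_z\varphi_3\big)
=-\int_{\Omega^\eta}\bu_h\cdot(\Delta_x\bp_h+\nabla_x\dv_x\bp_h).
\]
By \eqref{point} and \eqref{hardy}, this is also bounded by $C\|\nabla\bu\|(1+N)$.

For the remaining term put $Q=\int_0^\eta\bu_h\,dz$, so that $\dv Q=-\eta_t$. Since $\partial_z^2\bp_h=12q/\eta^3$,
\[
\int_{\Omega^\eta}\partial_z\bu_h\cdot\partial_z\bp_h
=-12\int_\Gamma\frac{\zeta\,Q\cdot\nabla\eta}{\eta^3}
=6\int_\Gamma\zeta\,Q\cdot\nabla\eta^{-2}
=-6\frac d{dt}\int_\Gamma\frac\zeta\eta-6\int_\Gamma\frac{Q\cdot\nabla\zeta}{\eta^2}.
\]
The last integral is $O(\|\nabla\bu\|)$, because $\eta\ge c_0$ on the support of $\nabla\zeta$. Finally, $\mu\|\nabla\bu\|\le\eps\sqrt\cD$.

\emph{The time derivative.} By \eqref{point} and $H^2(\Gamma)\subset L^\infty(\Gamma)$, we have $\|\eta\,\partial_t\bp^\eta\|_{L^2(\Omega^\eta)}\le C\|\eta_t\|_{H^2}$. Hence \eqref{hardy} and \eqref{bounds} give
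\[
\varrho|(\bu,\partial_t\bp^\eta)|\le C\varrho\|\nabla\bu\|(1+\|\Delta\eta_t\|)
\le C\Big(\frac\varrho{\sqrt\mu}\sqrt\cD+\frac\varrho{\sqrt{\mu\tau}}\cD\Big)\le C(\eps\sqrt\cD+\eps^2\cD).
\]

\emph{The convective term.} In the gap, $|\nabla\bp^\eta|\le C(\eta^{-2}+A_1/\eta+|\nabla^2q|)$. By \eqref{hardy} and \eqref{aniso},
\[
\int_{\Omega^\eta}|\bu|^2\Big(\frac1{\eta^2}+\frac{A_1}\eta\Big)
\le\|\nabla\bu\|^2+\int_\Gamma A_1\sup_z|\bu|^2\le C\|\nabla\bu\|^2 .
\]
The second inequality in \eqref{aniso} gives
\[
\int_\Omega|\bu|^2(|q|+|\nabla q|+|\nabla^2q|)\le C\|\bu\|\,\|\nabla\bu\|(1+N).
\]
We conclude using $\varrho\|\nabla\bu\|^2\le\eps^2\cD$ and $\sqrt\varrho\,\|\bu\|\le C$.
\end{proof}

\begin{prop}[\textbf{Entropy identity}]\label{prop:ent}
Every weak solution on a bounded interval $[0,T)$ satisfies, for a.a. $t$,
\begin{equation}\label{ent}
6\mu\int_\Gamma\frac\zeta{\eta(t)}+\frac\tau2N(\eta(t))^2=\int_0^tP(\eta)+R(t),
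\end{equation}
where $|R(t)|\le C_T(\eps+\eps^2)$. Moreover, $\int_0^TN(\eta)^2\le C_T(1+\eps^2)$.
\end{prop}

\begin{proof}
\emph{Step 1: regularity.} Work on a compact time interval, on which $\eta\ge c>0$. For radial $\psi\in C_c^\infty(\Gamma)$ put
\[
y(t):=\tau(\Delta\eta,\Delta\psi)+m(\eta_t,\psi)+\varrho(\bu,E_c\psi).
\]
By \eqref{weak}, we have $y(0)=0$ and
\[
\dot y+\frac y\tau=\frac{m(\eta_t,\psi)+\varrho(\bu,E_c\psi)}\tau+(\varrho\,\bu\otimes\bu-\mu\nabla\bu,\nabla E_c\psi).
\]
The $L^1_t$ norm of the right-hand side is at most a multiple of $\|\psi\|_{H^1}$. Hence $\Delta^2\eta\in L^\infty_tH^{-1}$, and $\eta\in L^\infty_tH^3_{\mathrm{loc}}$. This bound depends on $c$ and on the parameters, and it is used only to justify the next step.

\emph{Step 2: testing.} Extend the solution to $t<0$ by $(0,\eta_0)$. If $\psi(1)=0$, the integrand of \eqref{weak} vanishes for $t<0$, so we may use test pairs compactly supported in $(-1,T)$.

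Let $q$ be a smooth radial field compactly supported in $(-1,T)\times\Gamma$. Approximate $\chi$ in $H^2(0,1)$ by smooth functions $\chi_j$ which equal one near $1$ and satisfy $\chi_j(0)=\chi_j'(0)=0$. With $\chi_j$ in place of $\chi$, the pair $(\bp[q,f^\eta],\dv q)$ is flat. It belongs to $H^1_t(V\times\cT)$, because $\eta\in H^1_tH^2\cap L^\infty_tW^{1,\infty}$ and $\eta\ge c$. As $j\to\infty$, the fields converge in $L^\infty_tH^1\cap H^1_tL^2$. Thus \eqref{weak} holds for $\chi$ itself.

By Step 1, the two plate terms containing $\Delta\psi$ can be written as
\[
\int\big[(\nabla\Delta\eta,\nabla\psi)-\tau(\nabla\Delta\eta,\nabla\psi_t)\big]\,dt .
\]
In this form the identity extends to compactly supported $q\in H^1_tH^2$. All terms except the one with $\tau$ are continuous for $q\in L^4_tH^2\cap H^1_tH^1$.

Take $q=S(\theta Sq^\eta)$, where $S$ is an even mollifier in time and $\theta\in C_c^\infty(-1,T)$. The term with $\tau$ equals
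\[
\tau\int\theta\,(\nabla\Delta S\eta_t,\nabla\psi^{S\eta})
=-\frac\tau2\int\dot\theta\,N(S\eta)^2-\tau\int\theta\,(\Delta S\eta_t,\dv G(S\eta)).
\]
We can now remove the mollifier. Put
\[
\cH:=6\mu\int_\Gamma\frac\zeta\eta+\frac\tau2N^2-m(\eta_t,\psi^\eta)-\varrho(\bu,\bp^\eta).
\]
We obtain $\dot\cH=P+\mathcal R$ in distributions on $(-1,T)$, where
\begin{multline*}
\mathcal R=\tau(\Delta\eta_t,\dv G)+m\int_\Gamma\zeta|\nabla\eta_t|^2
-\varrho(\bu,\partial_t\bp^\eta)-\varrho(\bu\otimes\bu,\nabla\bp^\eta)\\
+\mu(\nabla\bu,\nabla\bp^\eta)+6\mu\frac d{dt}\int_\Gamma\frac\zeta\eta .
\end{multline*}

\emph{Step 3: estimates.} We have $\tau\|\Delta\eta_t\|\le\eps\sqrt\cD$ and $m\|\nabla\eta_t\|^2\le C\eps^2\cD$. Together with \eqref{PN} and Lemma~\ref{lem:fluid}, this gives
\[
|\mathcal R|\le C\big(\eps\sqrt\cD\,(1+N)+\eps^2\cD\big).
\]
The last two terms of $\cH$ are $O(\sqrt m+\sqrt\varrho)=O(\eps)$. For $t<0$ we have $N=0$, so $\cH=O(\mu)$ there. Since $P\le C-N^2/2$ and $\int_0^T\cD\le C$, integration and Young's inequality give $\int_0^TN^2\le C_T(1+\eps^2)$. It follows that $\int_0^T|\mathcal R|\le C_T(\eps+\eps^2)$.
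\end{proof}

\subsection{Absence of contact}

Consider a weak solution on $[0,T)$ with $T<\infty$. By \eqref{bounds}, $\eta$ extends continuously to $t=T$ with values in $H^2$. By \eqref{ent}, $P\le C$ and lower semicontinuity,
\[
\int_\Gamma\frac\zeta{\eta(T)}<\infty,\qquad N(\eta(T))<\infty .
\]
Any zero of $\eta(T)$ lies in $B_{r_0}$, where $\eta(T)$ is a non-negative radial $H^3$ function. Near a zero at $r=s>0$ it is $C^2$, so $\eta(T)\le C(r-s)^2$. Near the origin, the radial $H^1$ function $\Delta\eta(T)$ is $O(\sqrt{\ln(1/r)})$, so a zero there gives $\eta(T)\le Cr^2\sqrt{\ln(1/r)}$. In both cases $1/\eta(T)$ is not integrable. Hence $\min\eta(T)>0$.

In particular, $T_*=\infty$ for the solution constructed above, and Theorem~\ref{main1} is proved.

\section{Elastic rebound -- proof of Theorem \ref{main2}}

\subsection{The dry shapes}

For $0<s<1$ put $L=\ln(1/s)$ and
\begin{align*}
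\alpha_1&=\frac{1-s^2}2,&\beta_1&=\frac L2-\frac{1-s^2}4,\\
\alpha_0&=\frac{1-s^2}4-\frac{s^2L}2,&\beta_0&=\frac{(1+s^2)L-(1-s^2)}4 .
\end{align*}
Suppose that $\eta$ is biharmonic for $s<r<1$, with $\eta(s)=\eta'(s)=0$. Then $\Delta\eta=a+b\ln(r/s)$ there, for some $a$ and $b$. After two integrations, the boundary conditions $\eta'(1)=\kappa$ and $\eta(1)=Y:=Z+\kappa/2$ become
\begin{equation}\label{system}
a\alpha_1+b\beta_1=\kappa,\qquad a\alpha_0+b\beta_0=Y .
\end{equation}
Direct computation gives
\begin{equation}\label{ident}
\begin{gathered}
W:=\alpha_0\beta_1-\alpha_1\beta_0=\frac{s^2}4(\sinh^2L-L^2)>0,\qquad \alpha_0-L\alpha_1=-\beta_1<0,\\
\partial_s\alpha_1=-s,\qquad\partial_s\alpha_0=-sL,\qquad\partial_s\beta_i=-\alpha_i/s .
\end{gathered}
\end{equation}
Put $Y_*(s):=\kappa\beta_0/\beta_1$. Then $\partial_sY_*=-\kappa W/(s\beta_1^2)<0$, and $Y_*$ decreases from $\kappa/2$ to $0$. The solution of \eqref{system} is
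\begin{equation}\label{ab}
a(s,Y)=\frac{\beta_1}W\,(Y-Y_*(s)),\qquad b(s,Y)=\frac{\kappa\alpha_0-Y\alpha_1}W .
\end{equation}
Differentiating \eqref{system} in $s$ at fixed $Y$ and using \eqref{ident}, we obtain
\begin{equation}\label{db}
\partial_sb=-\frac{s\beta_1}W\,a .
\end{equation}

\begin{lem}\label{lem:dry}
For $Z\ge0$ we have $\eta_*(Z)=Z+\kappa r^2/2$ and $F_*(Z)=0$. For $-\kappa/2<Z<0$, define $s_*$ by $Y_*(s_*)=Z+\kappa/2$. Then
\[
\eta_*(Z)=0\ \text{ on }B_{s_*},\qquad
\Delta\eta_*(Z)=\frac{\kappa\ln(r/s_*)}{\beta_1(s_*)}\ \text{ for }r>s_*,\qquad
F_*(Z)=\frac{2\pi\kappa}{\beta_1(s_*)} .
\]
The function $\Phi$ is convex and $C^1$, the function $F_*$ is locally Lipschitz, and $Z\mapsto\eta_*(Z)\in H^2$ is continuous. Every $\eta\ge0$ of the form \eqref{shape} satisfies
\begin{equation}\label{coerc}
\frac12\|\Delta(\eta-\eta_*(Z))\|^2\le\cE(\eta)-\Phi(Z).
\end{equation}
\end{lem}

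\begin{proof}
Define $\eta_*$ and $F_*$ by the stated formulas. Then $\eta_*\ge0$, and it has the form \eqref{shape} by \eqref{system}. For $Z<0$ and $\psi\in\cT$, Green's formula gives
\[
(\Delta\eta_*,\Delta\psi)=F_*\,(\psi(s_*)-\psi(1)).
\]
For $Z\ge0$ the left-hand side vanishes. Hence any $\eta\ge0$ of the form \eqref{shape}, with $\tilde Z$ in place of $Z$, satisfies
\begin{equation}\label{vi}
\cE(\eta)\ge\cE(\eta_*(Z))-F_*(Z)(\tilde Z-Z)+\frac12\|\Delta(\eta-\eta_*(Z))\|^2 .
\end{equation}
Taking $\tilde Z=Z$ identifies the minimizer and proves \eqref{coerc}. Inequality \eqref{vi} also shows that $-F_*(Z)$ is a subgradient of $\Phi$ at $Z$.

As $Z\uparrow0$, we have $s_*\to0$ and $F_*\to0$, while $dF_*/dZ=-2\pi\alpha_1/W\to-16\pi$. Thus $F_*$ is locally Lipschitz, and $\Phi$ is convex with $\Phi'=-F_*$. The continuity of $\eta_*$ follows from \eqref{vi}.
\end{proof}

The solution of \eqref{dry} conserves $\frac12\dot Z_*^2+gZ_*+\Phi(Z_*)$. Hence $\eta_*(Z_*)\in\cA$, and $Z_*+\kappa/2\ge c_0$. Since the potential is convex, $Z_*$ is global and periodic.

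\subsection{Shapes with adhesion and trapped fluid}

Fix a smooth $\psi_0\in\cT$ which vanishes on $B_{r_0}$ and equals one near $\partial\Gamma$. We measure the elastic force on the ring by
\[
F(\eta):=-(\Delta\eta,\Delta\psi_0).
\]
We call $\eta\in\cA$ an \emph{equilibrium} if $N(\eta)<\infty$ and $\Delta^2\eta$ is constant on each component of $\{\eta>0\}$, the constant being zero on the component adjacent to $\partial\Gamma$. The other constants are the pressures in pockets of trapped fluid, of which there may be infinitely many. No sign is imposed on the force exerted by the bottom.

\begin{prop}\label{prop:eq}
Let $\eta$ be an equilibrium, and let $X\ge\cE(\eta)-\Phi(Z)$. Then:
\begin{enumerate}
\item[(a)] $F(\eta)\le F_*(Z)$;
\item[(b)] $F_*(Z)-F(\eta)\le C_JX$ if $Z$ belongs to a compact set $J\subset(-\kappa/2,0)$;
\item[(c)] $P(\eta)\le2\kappa F(\eta)$ if $Z\ge0$;
\item[(d)] $P(\eta)\le0$ if $X=0$.
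\end{enumerate}
\end{prop}

\begin{proof}
If $\eta>0$ for all $r>0$, then $\Delta\eta=a+b\ln r$. The $H^3$ regularity at the origin forces $b=0$. Hence $w=0$, $Z\ge0$ and $F=P=0$, and all claims hold.

Otherwise, let $s\in(0,r_0)$ be the largest radius at which $\eta$ vanishes. Near this radius $\eta$ is $C^2$. Thus $\eta'(s)=0$ and $a:=\Delta\eta(s)=\eta''(s)\ge0$. For $r>s$ we have $\Delta\eta=a+b\ln(r/s)$, with $a,b$ given by \eqref{ab}. Integrating over this annulus, and using $\psi^\eta=\Delta\eta$ on $B_{r_0}$, we find
\begin{equation}\label{FP}
F(\eta)=2\pi b,\qquad P(\eta)=aF(\eta)-\int_{B_s}|\nabla\Delta\eta|^2 .
\end{equation}

\emph{Step 1: a Pohozaev identity.} Put $\psi=\dv(x\eta)=2\eta+r\eta'\in H^2(B_s)$. It vanishes on $\{\eta=0\}$. On each component $U\subset B_s$ of $\{\eta>0\}$, it belongs to $H^1_0(U)$ and has mean zero. Since $\Delta^2\eta$ is constant on $U$, we get $\int_U\nabla\Delta\eta\cdot\nabla\psi=0$. Also $\nabla\psi=0$ a.e. on $\{\eta=0\}$.

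We sum over the components and use $\Delta\psi=4\Delta\eta+x\cdot\nabla\Delta\eta$ and $\psi'(s)=sa$. This gives
\[
0=-\int_{B_s}\nabla\Delta\eta\cdot\nabla\psi
=\int_{B_s}\Delta\eta\,\Delta\psi-2\pi s^2a^2
=3\int_{B_s}|\Delta\eta|^2-\pi s^2a^2 .
\]
Replacing $\eta$ by zero on $B_s$ gives a competitor in the definition of $\Phi(Z)$. Therefore
\begin{equation}\label{poh}
X\ge\frac12\int_{B_s}|\Delta\eta|^2=\frac\pi6s^2a^2 .
\end{equation}
If $X=0$, then $a=0$, and (d) follows from \eqref{FP}.

\emph{Step 2: the case $Z\ge0$.} Here $Y\ge\kappa/2$, so \eqref{ab} gives
\[
b\le\frac{\kappa(\alpha_0-\alpha_1/2)}W=-\frac{\kappa s^2L}{2W}<0 .
\]
By \eqref{system}, $a=(\kappa-b\beta_1)/\alpha_1\ge2\kappa$. Now \eqref{FP} gives (a) and (c).

\emph{Step 3: the case $Z<0$.} By \eqref{ab}, the inequality $a(\sigma,Y)\ge0$ holds exactly when $\sigma\ge s_*$. Hence $s\ge s_*$. Since $F_*(Z)=2\pi b(s_*,Y)$, formula \eqref{db} gives
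\[
F_*(Z)-F(\eta)=2\pi\int_{s_*}^s\frac{\sigma\beta_1(\sigma)}{W(\sigma)}\,a(\sigma,Y)\,d\sigma\ge0 .
\]
This proves (a). If $Z\in J$, then $[s_*,r_0]$ lies in a fixed compact subset of $(0,1)$. On this set, $a(\sigma,Y)$ is comparable to $\sigma-s_*$ for $\sigma\ge s_*$, by \eqref{ab} and $\partial_sY_*<0$. Consequently,
\[
F_*(Z)-F(\eta)\le C_J(s-s_*)^2\le C_Ja^2 ,
\]
and (b) follows from \eqref{poh}.
\end{proof}

\subsection{Passing to the limit $\eps\to0$}

Fix $T>0$, and write $F_n(t)=F(\eta_n(t))$ and $P_n(t)=P(\eta_n(t))$. It suffices to prove the theorem along a subsequence of an arbitrary subsequence.

The smooth pair $(E_{c_0}\psi_0,\psi_0)$ is flat for every element of $\cA$. Using it in \eqref{weak}, we get from \eqref{bounds}
\[
\dot Z_n(t)=\int_0^t(F_n-g)+O(\eps_n)\qquad\text{for a.a. }t\in(0,T).
\]
The functions $F_n$ are bounded. We may therefore assume that $F_n\rightharpoonup\overline F$ weakly* in $L^\infty(0,T)$ and $Z_n\to Z$ in $W^{1,\infty}(0,T)$, where
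\begin{equation}\label{limode}
\ddot Z=\overline F-g,\qquad Z(0)=Z_0,\quad\dot Z(0)=0 .
\end{equation}
Define the energy deficit
\[
X(t):=gZ_0-\frac12\dot Z(t)^2-gZ(t)-\Phi(Z(t)).
\]
By \eqref{energy}, uniformly for a.a. $t\in(0,T)$,
\begin{equation}\label{excess}
\cE(\eta_n(t))-\Phi(Z_n(t))+\int_0^t\cD_n\le X(t)+o(1).
\end{equation}
In particular, $X\ge0$. By \eqref{limode}, $X$ is Lipschitz and
\begin{equation}\label{Xdot}
X(0)=0,\qquad\dot X=(F_*(Z)-\overline F)\,\dot Z .
\end{equation}
Proposition~\ref{prop:ent} and \eqref{PN} give
\begin{equation}\label{Pn}
P_n\le C,\qquad\int_0^T|P_n|\le C_T,\qquad\liminf_{n\to\infty}\int_0^tP_n\ge0\quad\text{for all }t\in[0,T].
\end{equation}

We have no compactness of $\eta_n$ in time at this stage. The next lemma identifies the cluster points at each fixed time instead.

\begin{lem}\label{lem:cluster}
After passing to a subsequence, the following holds for a.a. $t\in(0,T)$. If $\eta_n(t)\rightharpoonup\eta$ in $H^2$ along a further subsequence on which $N(\eta_n(t))$ is bounded, then $\eta$ is an equilibrium. Its ring height is $Z(t)+\kappa/2$, and $\cE(\eta)-\Phi(Z(t))\le X(t)$.
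\end{lem}

\begin{proof}
Put $\delta_n=\eps_n\sqrt{\tau_n}$ and $d_n(t)=\delta_n^{-1}\int_t^{t+\delta_n}\cD_n$. Then $\int_0^Td_n\le C$, so we may assume that $\eps_nd_n(t)\to0$ for a.a. $t$. Fix such a $t$ for which \eqref{excess} holds. The statements about the height and the energy follow by lower semicontinuity. By \eqref{bounds},
\begin{equation}\label{window}
\sup_{t\le t'\le t+\delta_n}\|\eta_n(t')-\eta_n(t)\|_{H^2}\le C\delta_n\big(1+\sqrt{d_n(t)/\tau_n}\big)\to0 .
\end{equation}

Let $U$ be a component of $\{\eta>0\}\cap\Gamma$, and let $\psi\in C_c^\infty(U)$ be radial. If $U$ is not adjacent to $\partial\Gamma$, assume that $\int\psi=0$. Then $\eta\ge2c>0$ on $\overline\Gamma\cap\operatorname{supp}q_\psi$ for some $c$. By \eqref{window}, the smooth pair $(E_c\psi,\psi)$ is flat for $\eta_n$ on $[t,t+\delta_n]$ when $n$ is large.

Use this pair in \eqref{weak}, multiplied by $\delta_n^{-1}\theta((\,\cdot-t)/\delta_n)$, where $\theta\in C_c^\infty(0,1)$ has integral one. The term $(\Delta\eta_n,\Delta\psi)$ contributes $(\Delta\eta,\Delta\psi)+o(1)$. Dropping the index $n$, the other terms are bounded by a constant times
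\[
\frac m\delta\Big(1+\sqrt{\frac d\tau}\Big)+\frac\varrho\delta\sqrt{\frac d\mu}+\frac\varrho\mu d+\sqrt{\mu d}+\sqrt{\tau d}
\le C\big(\eps+\eps\sqrt d+\eps^2d\big),
\]
which tends to zero. Thus $(\Delta\eta,\Delta\psi)=0$ for all such $\psi$, and $\eta$ is an equilibrium.
\end{proof}

Let $\alpha\in\mathbb R$ and $\beta>0$. For a.a. $t$ we claim that
\begin{equation}\label{limsup}
\limsup_{n\to\infty}\,(\alpha F_n(t)+\beta P_n(t))\le\sup_\eta\,(\alpha F(\eta)+\beta P(\eta)),
\end{equation}
where the supremum is over the equilibria with the height and the energy bound of Lemma~\ref{lem:cluster}. Indeed, if the left-hand side is finite, then $N(\eta_n(t))$ is bounded along a subsequence which attains it, by \eqref{PN}. Now apply the lemma, \eqref{usc} and the weak continuity of $F$.

The functions $\alpha F_n+\beta P_n$ are uniformly bounded from above, so Fatou's lemma allows us to integrate the bounds that follow from \eqref{limsup}. For $\alpha=1$ and any interval $I\subset(0,T)$, Proposition~\ref{prop:eq}(a) and \eqref{Pn} give
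\[
\int_I\overline F\le\int_IF_*(Z)+C_T\beta .
\]
We let $\beta\to0$, and argue in the same way with $\alpha=-1$ and part (b). It follows that, almost everywhere,
\begin{equation}\label{twosided}
\overline F\le F_*(Z),\qquad\text{and}\qquad F_*(Z)-\overline F\le C_JX\ \text{ whenever }Z\in J .
\end{equation}

Next, suppose that $X=0$ on $[0,t_0]$ and $Z\ge0$ on $[t_0,t_1]$. We use \eqref{limsup} with $\beta=1$. On $(0,t_0)$ we take $\alpha=0$ and apply part (d). On $(t_0,t_1)$ we take $\alpha=-2\kappa$ and apply part (c). Together with \eqref{Pn}, this gives
\[
0\le\liminf_{n\to\infty}\int_0^{t_1}P_n\le2\kappa\int_{t_0}^{t_1}\overline F .
\]
Since $\overline F\le F_*(Z)=0$ on $(t_0,t_1)$, we have shown that
\begin{equation}\label{noadh}
X=0\text{ on }[0,t_0]\ \text{ and }\ Z\ge0\text{ on }[t_0,t_1]\quad\Longrightarrow\quad\overline F=0\text{ a.e. on }(t_0,t_1).
\end{equation}

\subsection{Identification of the limit}

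Let $t_0\in[0,T]$ be the largest time such that $\overline F=F_*(Z)$ a.e. on $(0,t_0)$. By \eqref{Xdot}, $X=0$ on $[0,t_0]$. Since $gZ_0>0$, it follows that $(Z,\dot Z)(t_0)\ne(0,0)$. If $t_0<T$, one of three cases occurs.
\begin{enumerate}
\item $Z(t_0)<0$. By \eqref{Xdot} and \eqref{twosided}, $\dot X\le CX$ near $t_0$. Gronwall's lemma gives $X=0$ there, and hence $\overline F=F_*(Z)$.
\item $Z(t_0)=0$ and $\dot Z(t_0)<0$. On some interval $(t_0,t_1)$ we have $Z<0$ and $\dot Z<0$. By \eqref{Xdot} and the first inequality in \eqref{twosided}, $\dot X\le0$ there, so $X=0$. The second inequality, applied on compact subintervals, gives $\overline F=F_*(Z)$.
\item $Z(t_0)>0$, or $Z(t_0)=0$ and $\dot Z(t_0)>0$. Then $Z\ge0$ on some interval $[t_0,t_1]$, and \eqref{noadh} gives $\overline F=0=F_*(Z)$ there.
\end{enumerate}
Each case contradicts the maximality of $t_0$. Therefore $\overline F=F_*(Z)$ and $X=0$ on $[0,T]$. Since $F_*$ is locally Lipschitz, $Z=Z_*$.

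Finally, \eqref{excess} and \eqref{coerc} yield
\[
\esssup_{0<t<T}\|\Delta(\eta_n-\eta_*(Z_n))\|^2+\int_0^T\cD_n\to0 .
\]
The function $\eta_n-\eta_*(Z_n)$ belongs to $H^2_0(\Gamma)$, and $\eta_*$ is continuous. This completes the proof of Theorem~\ref{main2}.

\section{No rebound without deformation -- proof of Theorem \ref{main3}}

The construction of Section~4 applies with $\cT=\mathbb R$, and gives a rigid weak solution up to the first zero of $Z$. For any rigid weak solution we have $N=0$ and $q^\eta=\kappa\zeta x$. The function $\psi_1:=2\kappa-\psi^\eta$ is smooth, independent of time, and zero on $B_{r_0}$.

As in Step 2 of Proposition~\ref{prop:ent}, we may test \eqref{weak} with the pair $(\bp^\eta+E_{c_0}\psi_1,\,2\kappa)$, multiplied by a function of time. Lemma~\ref{lem:fluid} and \eqref{bounds} give, for a.a. $t<T$,
\begin{equation}\label{rigid}
2\kappa\big((1+\pi m)\dot Z+gt\big)=6\mu\int_\Gamma\frac\zeta{Z+\kappa r^2/2}+O_T(\eps+\eps^2).
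\end{equation}
The left-hand side is bounded, while the integral tends to infinity as $Z\downarrow0$. Hence $Z$ does not reach zero in finite time, and the constructed solution is global.

Now let $\eps_n\to0$. Along a subsequence, $Z_n$ converges locally uniformly to a Lipschitz function $Z\ge0$ with $Z(0)=Z_0$. By \eqref{rigid}, $\dot Z=-gt$ on the open set $\{Z>0\}$. Thus $Z$ falls freely until it reaches zero, and it cannot become positive again. This determines the limit and proves Theorem~\ref{main3}.

\appendix
\section{Some technical results}

\begin{lem}\label{lem:A}
The bounds \eqref{Abounds} hold on $\cA$, provided that $K\ge K_0(g,\kappa,Z_0)$.
\end{lem}
\begin{proof}
The $H^2$ bound, and with it the upper bound on $\eta$, follows from $w\in H^2_0$ and $-\kappa/2\le Z\le Z_0$. Next,
\[
r\eta'(r)=\int_0^r\Delta\eta(s)\,s\,ds=\kappa-\int_r^1\Delta\eta(s)\,s\,ds .
\]
By the Cauchy--Schwarz inequality, the first expression gives $|\eta'|\le C$. The second gives $\eta'\ge\kappa/2$ on an interval $[1-2\delta,1]$, with $\delta>0$ independent of $\eta$. Since $\eta\ge0$, we may take $r_0=1-\delta$ and $c_0=\kappa\delta/2$.
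\end{proof}

\begin{lem}
Let $\bv\in H_0^1(\Omega)$ be extended by zero, and let $\eta,\tilde\eta\in C(\overline\Gamma)$. Then
\begin{gather}
\|\bv\circ\eta\|^2\le2\|\bv\|\,\|\nabla\bv\|,\qquad
\|\bv\circ\eta-\bv\circ\tilde\eta\|^2\le\|\eta-\tilde\eta\|_{L^\infty}\|\nabla\bv\|^2,\label{tr}\\
\|\bv/\eta\|_{L^2(\Omega^\eta)}\le\|\nabla\bv\|\qquad\text{if }\eta>0,\label{hardy}\\
\Big\|\sup_z|\bv|^2\Big\|_{L^2(B_2)}\le C\|\nabla\bv\|^2,\qquad
\Big\|\int|\bv|^2\,dz\Big\|_{L^2(B_2)}\le C\|\bv\|\,\|\nabla\bv\| .\label{aniso}
\end{gather}
\end{lem}
\begin{proof}
Inequalities \eqref{tr} and \eqref{hardy} follow by integration along vertical lines. For the first inequality in \eqref{aniso}, use $\sup_z|\bv|^4\le4\int|\bv|^3|\partial_z\bv|\,dz$ and $H_0^1(\Omega)\subset L^6(\Omega)$. For the second, apply Minkowski's inequality and then Ladyzhenskaya's inequality on horizontal slices.
\end{proof}

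The next lemma is a local version of inequalities in \cite{GH,T}.

\begin{lem}\label{lem:Lambda}
Let $p\in\{2,3\}$, let $\eta\in\cA\cap W^{2,p}(B_{r_0})$ be positive, and put $\Lambda=|\nabla\eta|/\sqrt\eta$. Then
\[
\|\Lambda^2\|_{L^p(B_{r_0})}\le C\big(1+\|\nabla^2\eta\|_{L^p(B_{r_0})}\big).
\]
\end{lem}
\begin{proof}
Integrate $\dv(\eta^{1-p}|\nabla\eta|^{2p-2}\nabla\eta)$ over $B_{r_0}$. The boundary term is bounded by \eqref{Abounds}, so
\[
(p-1)\int_{B_{r_0}}\Lambda^{2p}\le C+C\int_{B_{r_0}}\Lambda^{2p-2}|\nabla^2\eta| .
\]
Young's inequality concludes the proof.
\end{proof}

\begin{lem}\label{lem:dense}
Let $\eta\in\cA$ be positive, and let $(\bv,\psi)\in V\times\cT$ satisfy $\bv\circ\eta=\psi\ez$. Then there are flat pairs $(\bv_\delta,\psi)$ for $\eta$ such that $\bv_\delta\to\bv$ in $L^2(\Omega)$.
\end{lem}
\begin{proof}
After subtracting $(E_c\psi,\psi)$ with $c=\min\eta$, we may assume that $\psi=0$. The field $Q(x,z)=-\int_0^z\bv_h(x,s)\,ds$ belongs to $H^1(\Omega)$, and $\bv=(-\partial_zQ,\dv_xQ)$. The field $Q\circ\eta$ is radial and has zero divergence in $\Gamma$, so it vanishes. Away from the axis, the radial component of $rQ$ is an $H^2$ function of the two variables $(r,z)$. Hence $Q$ is continuous near the ring and vanishes on it.

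Let $\theta_\delta$ be a smooth axisymmetric cut-off which equals one within distance $\delta$ of the graph of $\eta$, vanishes at distance greater than $2\delta$, and satisfies $|\nabla\theta_\delta|\le C/\delta$. Put $Q_\delta=(1-\theta_\delta)Q$ and $\bv_\delta=(-\partial_zQ_\delta,\dv_xQ_\delta)$. For small $\delta$ we have $\bv_\delta\in V$, the pair $(\bv_\delta,0)$ is flat, and
\[
|\bv-\bv_\delta|\le\theta_\delta|\bv|+C|Q|\,|\nabla\theta_\delta| .
\]
The first term tends to zero in $L^2$. Over $\Gamma$, the $L^2$ norm of the second is at most $C\|\bv\|_{L^2(\{|z-\eta|<C\delta\})}$, by integration along vertical lines, and so it tends to zero. The rest of its support is a neighborhood of the ring of volume $O(\delta^2)$, on which $Q=o(1)$. This contribution tends to zero as well.
\end{proof}

\end{document}
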